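\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\def\L{\mathbf{L}}
\def\R{{\mathbb R}}
\def\O{{\cal O}}
\def\D{{\cal D}}
\def\C{{\cal C}}
\def\Av{{\mathbb A}}
\def\ve{\varepsilon}
\def\gap{\operatorname{gap}}
\def\osc{\operatorname{osc}}
\newcommand{\kn}[1]{[\![#1]\!]}
\newcommand{\step}[1]{\medskip\noindent{\bf #1.}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\eop}{\hfill$\square$\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]

\begin{document}

\title{\bf Eternal Solutions and Local Patterns of Vanishing Viscosity for Systems of Conservation Laws}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
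We study viscous approximations to strictly hyperbolic $n\times n$ systems of conservation laws at the length scale of the viscosity. The initial data are only required to have small total variation and to converge in $\L^1$. For genuinely nonlinear systems, we prove that the approximations converge at every point where the limit is continuous, and are uniformly close to a viscous profile near every point of a single shock. Where two shocks collide, their rescalings converge to an eternal solution which depends only on the three incoming states. The limits are described by a Liouville theorem, which allows linearly degenerate fields as well: the eternal solutions of small variation which look like $N$ shocks in the remote past form exactly an $N$-parameter family. The proofs rest on a maximum principle for the integrated linearized system, obtained by a nonlocal diagonalization.
\end{abstract}

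\tableofcontents

\section{Introduction}
\label{sec:1}

Consider a strictly hyperbolic system of $n$ conservation laws
\begin{equation}\label{cl}
u_t+f(u)_x=0,
\end{equation}
and its viscous approximation
\begin{equation}\label{vep}
u^\ve_t+f(u^\ve)_x=\ve\,u^\ve_{xx}\,.
\end{equation}
By the theorem of Bianchini and Bressan \cite{BB}, for initial data of small total variation the solutions $u^\ve$ converge in $\L^1_{loc}$ to the entropy solution $u$ of (\ref{cl}). This kind of convergence does not see the regions of size $\ve$ where viscosity matters most. It does not tell whether a shock of $u$ is approximated by a traveling wave, nor even whether $u^\ve\to u$ at a point where $u$ is continuous.

Bressan, Caravenna and Shen \cite{BCS} conjectured that, near a generic singularity of $u$, rescaled approximations converge to a specific {\it eternal solution}, defined for all $(t,x)\in\R^2$. At shocks and shock interactions, for the approximation (\ref{vep}), this should be a solution of
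\begin{equation}\label{v1}
u_t+f(u)_x=u_{xx}\,.
\end{equation}
They proved it for a scalar equation with convex flux, assuming that $u$ is piecewise Lipschitz near the point and that the data converge in $\C^1$ on the relevant intervals. Their argument uses comparison principles, Oleinik's inequality and a count of intersections of graphs, which are scalar tools.

Here we treat shocks and shock interactions for $n\times n$ systems, with no regularity beyond small total variation. Our assumptions are the classical ones.
\begin{itemize}
\item[{\bf (A1)}] {\it The flux $f$ is smooth near the origin of $\R^n$, and $A(u)\doteq Df(u)$ has real eigenvalues $\lambda_1(u)<\cdots<\lambda_n(u)$.}
\item[{\bf (A2)}] {\it Each characteristic field is genuinely nonlinear or linearly degenerate.}
\end{itemize}
We use coordinates $u=(u^1,\ldots,u^n)$ in which $A(0)={\rm diag}(\lambda_1^*,\ldots,\lambda_n^*)$, with $\lambda_i^*=\lambda_i(0)$, and set
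$$\D(\delta)\doteq\bigl\{w:\R\to\R^n\,;~~|w(-\infty)|+\hbox{Tot.Var.}\{w\}\le\delta\bigr\}.$$

\begin{definition}
A {\bf shock pattern} $\Pi$ with $N\geq0$ shocks consists of states $\omega_0,\ldots,\omega_N$ and speeds $\sigma_1>\cdots>\sigma_N$ such that, for each $k$ and some genuinely nonlinear family $i_k$,
$$f(\omega_k)-f(\omega_{k-1})=\sigma_k(\omega_k-\omega_{k-1}),\qquad \lambda_{i_k}(\omega_{k-1})>\sigma_k>\lambda_{i_k}(\omega_k).$$
Its size is $|\Pi|\doteq|\omega_0|+\sum_k|\omega_k-\omega_{k-1}|$. We identify $\Pi$ with the function on $\{t<0\}$ which takes the values $\omega_0,\ldots,\omega_N$, from left to right, on the sectors separated by the rays $x=\sigma_kt$.
\end{definition}

Let $S_k$ be the viscous profile of the $k$-th shock, that is, the orbit of
\begin{equation}\label{ode}
S'=f(S)-f(\omega_k)-\sigma_k(S-\omega_k)
\end{equation}
from $\omega_{k-1}$ to $\omega_k$, normalized by $S_k^{i_k}(0)=(\omega_{k-1}^{i_k}+\omega_k^{i_k})/2$. Write $\sigma=(\sigma_1,\ldots,\sigma_N)$. For $p\in\R^N$, the superposition of the profiles centered at $p_1,\ldots,p_N$ is
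$$S[p](x)\doteq\omega_0+\sum_{k=1}^N\bigl(S_k(x-p_k)-\omega_{k-1}\bigr).$$
We first classify the eternal solutions which originate from a shock pattern.

\begin{theorem}\label{t:1}
Assume {\bf (A1)-(A2)}. There exist $\delta_0,C_0>0$, depending only on $f$, such that the following holds for every shock pattern with $|\Pi|\le\delta_0$.
\begin{itemize}
\item[(i)] For each $p\in\R^N$ there is a unique eternal solution $W_p$ of (\ref{v1}), with values in $\D(C_0\delta_0)$, such that
\begin{equation}\label{Wp}
\lim_{t\to-\infty}\bigl\|W_p(t,\cdot)-S[p+\sigma t]\bigr\|_{\L^1}=0.
\end{equation}
\item[(ii)] Let $W$ be any eternal solution of (\ref{v1}), with values in $\D(C_0\delta_0)$, such that
\begin{equation}\label{down}
W(Rt,Rx)\to\Pi(t,x)\qquad\hbox{in }\L^1_{loc}(\{t<0\}),\quad\hbox{as }R\to+\infty.
\end{equation}
Then $W=W_p$ for exactly one $p\in\R^N$.
\end{itemize}
In particular, $W$ is constant if $N=0$, is a traveling wave if $N=1$, and is a translate of $W_0$ in space and time if $N=2$.
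\end{theorem}

The substance of the theorem is part (ii). No rate is assumed in (\ref{down}), and $W$ is not assumed to be close to any viscous profile. The constant $\delta_0$ does not depend on the number of shocks or on their relative strengths.

Next, we say that a solution $u$ of (\ref{cl}) has {\bf incoming pattern} $\Pi$ at the point $(\tau,\xi)$ if
$$u(\tau+rt,\,\xi+rx)\to\Pi(t,x)\qquad\hbox{in }\L^1_{loc}(\{t<0\}),\quad\hbox{as }r\to0+.$$
Given points $(\tau_\ve,\xi_\ve)$, we consider the rescaled solutions
$$U^\ve(t,x)\doteq u^\ve(\tau_\ve+\ve t,\,\xi_\ve+\ve x).$$
Their convergence is always meant to be uniform on bounded sets. By parabolic regularity it extends to all derivatives.

\begin{theorem}\label{t:2}
Assume {\bf (A1)}, and let all fields be genuinely nonlinear. There exists $\delta_1>0$ with the following property. Let $u^\ve$ solve (\ref{vep}), with $u^\ve(0,\cdot)\in\D(\delta_1)$ and $\|u^\ve(0,\cdot)-\bar u\|_{\L^1}\to0$, and let $u$ be the limit solution. Assume that at a point $(\tau,\xi)$, $\tau>0$, $u$ has an incoming pattern $\Pi$ with $N$ shocks.
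\begin{itemize}
\item[(i)] If $N=0$, then
\begin{equation}\label{N0}
\lim_{r\to0}\ \limsup_{\ve\to0}\ \sup_{|t-\tau|\le r,\ |x-\xi|\le r}|u^\ve(t,x)-\omega_0|=0.
\end{equation}
\item[(ii)] If $N=1$, then
\begin{equation}\label{N1}
\lim_{r\to0}\ \limsup_{\ve\to0}\ \sup_{|t-\tau|\le r}\ \inf_{\gamma\in\R}\ \sup_{|x-\xi|\le r}\Bigl|u^\ve(t,x)-S_1\Bigl(\frac{x-\gamma}\ve\Bigr)\Bigr|=0,
\end{equation}
and there are points $(\tau_\ve,\xi_\ve)\to(\tau,\xi)$ such that $U^\ve(t,x)\to S_1(x-\sigma_1t)$.
\item[(iii)] If $N=2$, there are points $(\tau_\ve,\xi_\ve)\to(\tau,\xi)$ such that $U^\ve\to W_0$.
\item[(iv)] If $N\ge3$, there are points $(\tau_\ve,\xi_\ve)\to(\tau,\xi)$ such that every sequence $\ve\to0$ has a subsequence along which $U^\ve$ converges to one of the solutions $W_p$, for a pattern made of two or more consecutive shocks of $\Pi$.
\end{itemize}
\end{theorem}

By the structure theorem for small BV solutions \cite{BLF}, \cite[Chapter 10]{B}, outside a countable set $u$ is either continuous or has a single Lax shock. Hence (i) and (ii) describe $u^\ve$ near all but countably many points, for arbitrary data of small variation, even if the shocks of $u$ are dense. In (iii) the two shocks may belong to the same family or to different ones.

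If a field is linearly degenerate, convergence of the data in $\L^1$ is not enough for (\ref{N0}). For $f=0$, an initial bump of width $\ve^{1/4}$ keeps its height up to time $\tau$. Our last result shows that it suffices to exclude such bumps in the incoming sectors.

\begin{theorem}\label{t:3}
In the setting of Theorem~\ref{t:2}, assume {\bf (A2)} in place of genuine nonlinearity.
\begin{itemize}
\item[(i)] All the conclusions remain valid provided that, for every compact set ${\cal K}\subset\{t<0\}$ which does not meet the rays $x=\sigma_kt$,
\begin{equation}\label{U}
\lim_{r\to0}\ \limsup_{\ve\to0}\ \sup_{(t,x)\in{\cal K}}\bigl|u^\ve(\tau+rt,\xi+rx)-\Pi(t,x)\bigr|=0.
\end{equation}
\item[(ii)] If $N=1$, then even without (\ref{U}) there are points $(\tau_\ve,\xi_\ve)\to(\tau,\xi)$ such that $U^\ve(t,x)\to S_1(x-\sigma_1t)$.
\end{itemize}
\end{theorem}

\begin{remark}{\rm
For $N\ge3$ the local pattern is not determined by $u$. Indeed, all the families $u^\ve(t,x)=W_p((t-\tau)/\ve,(x-\xi)/\ve)$ have the same inviscid limit, while modulo translations the $W_p$ still depend on $N-2$ parameters.}
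\end{remark}

\begin{remark}{\rm
We do not treat points reached by a centered compression, by infinitely many incoming shocks, or by a contact discontinuity. Where a new shock is formed from a continuous solution we obtain (\ref{N0}), but not the finer pattern of amplitude $\ve^{1/4}$, for which we refer to \cite{ACG,BCS,CG,WYZ}.}
\end{remark}

The plan of the paper is the following. Section~\ref{sec:2} recalls the results of \cite{BB} which we use, and some facts on profiles. In Section~\ref{sec:3} we transform the linear system $Z_t+A(u)Z_x=Z_{xx}$ into $n$ scalar equations, coupled only by terms of order zero whose total effect is small, uniformly in time. This is our substitute for the maximum principle. In Section~\ref{sec:4} it is used to turn $\L^1$ closeness to a pattern into uniform closeness to a superposition of profiles. Section~\ref{sec:5} shows that this closeness survives while the distance between the shocks shrinks from the macroscopic to the viscous scale. Since an unbounded number of scales is crossed, one cannot afford to lose a constant factor at each of them. The theorems are proved in Sections~\ref{sec:6} and \ref{sec:7}.

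For systems, viscous shock layers were described by Goodman and Xin \cite{GX} and by Yu \cite{Yu}, for piecewise smooth solutions with noninteracting shocks. For general small BV solutions, an $\L^1$ convergence rate was proved in \cite{BY}. In gas dynamics, particular families of viscous solutions converging to two interacting shocks between constant states were constructed in \cite{HWWY,SYZ} for different families, and recently in \cite{LWW} for the same family. The papers \cite{HWWY,LWW} deal with physical viscosity, which we do not. Eternal solutions of parabolic systems describing wave interactions were constructed by Serre \cite{Se}. Our proof of the existence part of Theorem~\ref{t:1} is the one in \cite{BCS}, with the stability estimate of \cite{BB} in place of $\L^1$ contraction. For scalar equations, viscous shock interactions were also studied in \cite{BD}, and Gallay and Scheel \cite{GS} investigated bounded eternal solutions, representing all of them in the case of Burgers' equation. We know of no earlier classification for systems under a hypothesis like (\ref{down}).

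Several ideas in the proof have earlier sources. Goodman \cite{Go} diagonalized the integrated equations approximately, around a single weak shock. The exact diagonalization of an ODE through a Riccati equation is classical, see \cite{Co}. The smallness condition in Section~\ref{sec:3} is of the type introduced by Khasminskii \cite{Kh}. Lemma~\ref{l:42} is a viscous analog of Dafermos' theorem that extremal backward characteristics are shock free \cite{Da}. As in \cite{BCS}, we use the full flux $f(u)-u_x$ to measure the distance from a profile.

\section{Review of BV estimates and viscous profiles}
\label{sec:2}

From now on {\bf (A1)-(A2)} are in force. All solutions take values in $\D(\delta)$, and all patterns have size at most $\delta$, where $\delta>0$ is small depending only on $f$. The constants $\delta_0,\delta_1$ in the theorems are sufficiently small multiples of $\delta$. The symbol $\O(1)$ denotes a quantity with a bound depending only on $f$. Constants called $C,c>0$ may depend also on $\delta$ and on $\Pi$. This distinction is essential in Section~\ref{sec:5}.

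We call $r_i(u)$ the unit right eigenvectors of $A(u)$, and $l_i(u)$ the left eigenvectors, normalized so that the $i$-th entry of $l_i$ equals $1$.

\subsection{Solutions with small total variation.}
We use the following results of \cite{BB} on the system (\ref{v1}).

\medskip\noindent{\bf (B1)} \cite[Theorem 1]{BB}. For all small $\delta'$, data in $\D(\delta')$ generate a unique global solution, with values in $\D(\O(1)\delta')$. Any two such solutions satisfy
\begin{equation}\label{stab}
\|u(t)-\tilde u(t)\|_{\L^1}\le\O(1)\,\|u(s)-\tilde u(s)\|_{\L^1},\qquad t\ge s.
\end{equation}

\noindent{\bf (B2)} \cite[Section 12]{BB}. There is a constant $K=\O(1)$ such that, if $u(s,x)=\tilde u(s,x)$ for $|x|\le X$, then
\begin{equation}\label{speed}
|u(t,x)-\tilde u(t,x)|\le\O(1)\,e^{K(t-s)+|x|-X},\qquad t\ge s.
\end{equation}
We take $K\ge2+2\max_i|\lambda_i^*|$.

\medskip\noindent{\bf (B3)} \cite[Sections 2--6 and 10]{BB}. After a waiting time $\hat t=\hat t(\delta)$, the solution is smooth with bounded derivatives, and $|u_x|=\O(1)\delta$. Moreover, there are scalars $v_i,\tilde\lambda_i$ and unit vectors $\tilde r_i$, determined pointwise by $(u,u_x,u_{xx})$ and by the constant $u(t,-\infty)$, such that
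\begin{gather}
u_x=\sum_iv_i\tilde r_i,\qquad |\tilde r_i-r_i(u)|+|\tilde\lambda_i-\lambda_i(u)|=\O(1)|v_i|,\qquad v_i=\O(1)|u_x|,\label{dec}\\
v_{i,t}+(\tilde\lambda_iv_i)_x-v_{i,xx}=\phi_i,\qquad \sup_t\|v_i(t)\|_{\L^1}+\iint|\phi_i|\,dx\,dt=\O(1)\delta.\label{src}
\end{gather}
For an eternal solution, letting the initial time tend to $-\infty$, we see that (B3) holds on all of $\R^2$. From (\ref{src}) it follows that, in the sense of distributions,
\begin{equation}\label{kato}
|v_i|_t+(\tilde\lambda_i|v_i|)_x-|v_i|_{xx}\le|\phi_i|.
\end{equation}

\subsection{Viscous profiles.}
Set
$$\beta\doteq\tfrac16\min_{i\ne j}|\lambda_i^*-\lambda_j^*|,\qquad \rho_m(y)\doteq e^{-m\beta|y|},\quad m=1,2,3.$$
Convolutions are taken in the space variable. Let $\Lambda$ be a real diagonal matrix whose diagonal entries have modulus at least $3\beta$. If $\|E\|_{\L^\infty}$ is small and $q,h$ are bounded on $\R$, then
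\begin{equation}\label{dich}
q'=(\Lambda+E(x))q+h\qquad\Longrightarrow\qquad|q|\le\O(1)\,\rho_2*|h|.
\end{equation}
Indeed, $|q|\le\O(1)\rho_3*(|E||q|+|h|)$, and one iterates this inequality using $\rho_3*\rho_2=\O(1)\rho_2$.

The standard center manifold analysis of weak shocks \cite{MP} gives the following. The only solutions of (\ref{ode}) which satisfy $|S(x)|\le\delta$ for all $x\in\R$ are among the constants $\omega_{k-1},\omega_k$ and the translates of $S_k$. The profile $S_k$ approaches its limits exponentially, and has total variation $\O(1)|\omega_k-\omega_{k-1}|$.

\begin{lemma}\label{l:21}
If $z$ is a bounded solution of $z'=(A(S_k)-\sigma_k)z$ on $\R$ and $z^{i_k}(0)=0$, then $z=0$. In particular, $(S_k^{i_k})'(0)\ne0$.
\end{lemma}
\pf Let $i=i_k$. We have $(z^j)'=(\lambda_j^*-\lambda_i^*)z^j+\O(1)\delta|z|$ for all $j$. Hence $|z^j|\le\O(1)\delta\,\rho_2*|z|$ for $j\ne i$, and $|z^i(x)|\le\O(1)\delta\,\bigl|\int_0^x|z|\bigr|$. This gives $\|\rho_1z\|_{\L^\infty}\le\O(1)\delta\|\rho_1z\|_{\L^\infty}$, so that $z=0$. For the last assertion take $z=S_k'$. \eop

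For $p\in\R^N$ we write $|p|=\max_k|p_k|$ and $\gap(p)\doteq\min_k(p_{k+1}-p_k)$, with $\gap(p)=+\infty$ if $N\le1$. Inserting $S[p+\sigma t]$ in (\ref{v1}) produces the residual $\sum_k\bigl(A(S[p+\sigma t])-A(S_k)\bigr)S_k'$, where $S_k$ is evaluated at $x-p_k-\sigma_kt$. Therefore
\begin{equation}\label{res}
\|\hbox{residual}\|_{\L^1}+\|\hbox{residual}\|_{\L^\infty}\le Ce^{-c\gap(p+\sigma t)}.
\end{equation}
If $u$ is a solution, then $z(t)=u(s+t)-S[p+\sigma t]$ satisfies $|z_t-z_{xx}|\le C(|z|+|z_x|)+|\hbox{residual}|$. By Duhamel's formula, for $0\le t\le T$ we get
\begin{equation}\label{short}
\|z(t)\|_{\L^\infty}+\sqrt t\,\|z_x(t)\|_{\L^\infty}\le C_T\Bigl(\|u(s)-S[p]\|_{\L^\infty}+e^{-c\gap(p)}\Bigr).
\end{equation}

\section{A maximum principle for the integrated system}
\label{sec:3}

In this section $u$ is a solution of (\ref{v1}), considered on a time interval where (B3) holds. We study the linear system
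\begin{equation}\label{lin}
Z_t+A(u)Z_x=Z_{xx}\,.
\end{equation}
It is solved by the constants, by $u$, and by $f(u)-u_x$. Hence it is also solved by
\begin{equation}\label{gk}
g_k\doteq f(u)-f(\omega_k)-\sigma_k(u-\omega_k)-u_x\,,
\end{equation}
which is the error made by $u(t,\cdot)$ in the profile equation (\ref{ode}). By the Rankine-Hugoniot equations, $\omega_k$ can be replaced by $\omega_{k-1}$ in (\ref{gk}).

\subsection{Integrals along viscous characteristics.}
Given a smooth drift $a(t,x)$, bounded together with its derivatives, let $L=\partial_t+a\partial_x-\partial_x^2$. Call $P_{s,t}$ the solution operator of $Lh=0$, from time $s$ to time $t$. It is positive and preserves constants. Define
$$G_sF(t,\cdot)\doteq\int_s^tP_{s',t}F(s',\cdot)\,ds',\qquad \kn{F}\doteq\sup_{s<t,\ x}G_s|F|(t,x).$$
Bounded functions satisfy $h(t)=P_{s,t}h(s)+G_s(Lh)(t)$. By comparison, for $h$ bounded and continuous,
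\begin{equation}\label{test}
0\le F\le-Lh+\tilde F\qquad\Longrightarrow\qquad\kn F\le\osc h+\kn{\tilde F}.
\end{equation}
Set
$$T_i\doteq\sum_{j\ne i}|v_j|,\qquad b\doteq\bigl(\rho_1*|u_x|^2\bigr)^{1/2}.$$
By (\ref{dec}),
\begin{equation}\label{tr}
\bigl(\lambda_i(u)-A(u)\bigr)u_x=\O(1)\bigl(T_i+|u_x|^2\bigr).
\end{equation}
We call $a$ an {\it $i$-drift} if $|a-\lambda_i(u)|=\O(1)b$. An integration by parts shows that $\int\rho_1|w|^2\le4\beta^{-2}\int\rho_1|w'|^2$ for bounded $w$ with $w(0)=0$. Hence every $i$-drift satisfies
\begin{equation}\label{hardy}
\int\rho_1(y)\,\bigl|a(t,x)-\lambda_i(u(t,x+y))\bigr|^2dy=\O(1)\,b^2(t,x).
\end{equation}

\begin{lemma}\label{l:31}
For every $i$-drift one has
$$\kn{T_i}+\kn{\rho_1*T_i}+\kn{b^2}+\kn{|u_x|^2}=\O(1)\delta.$$
\end{lemma}
\pf {\bf 1.} The first two bounds are a variant of the transversal estimate in \cite[Section 7]{BB}. For $j>i$, let $V(t,x)=\int_{-\infty}^x|v_j|\,dy$. By (\ref{kato}),
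$$(\tilde\lambda_j-a)|v_j|\le-LV+\|\phi_j(t)\|_{\L^1}.$$
Since $\tilde\lambda_j-a\ge\beta$, from (\ref{src}) and (\ref{test}) we obtain $\kn{v_j}=\O(1)\delta$. For $j<i$, use $V=\int_x^\infty|v_j|\,dy$. The same proof applies to each translate $v_j(t,x+y)$, uniformly in $y$. Integrating against $\rho_1(y)$ we get the bound on $\rho_1*T_i$.

\step2 Denote translation in $x$ by a superscript $y$. By (\ref{tr}),
$$Lu^y=(a-\lambda_i(u^y))u^y_x+\O(1)\bigl(T_i^y+|u_x^y|^2\bigr).$$
Since $|u|\le\delta$, it follows that
$$2|u_x^y|^2=-L|u^y|^2+2u^y\cdot Lu^y\le-L|u^y|^2+\O(1)\delta\Bigl(|a-\lambda_i(u^y)|^2+|u_x^y|^2+T_i^y\Bigr).$$
We first integrate this against $\rho_1(y)$ and use (\ref{hardy}), and then we take $y=0$. For $\delta$ small, this yields
$$b^2\le-L(\rho_1*|u|^2)+\O(1)\delta\,\rho_1*T_i,\qquad |u_x|^2\le-L|u|^2+\O(1)\delta\,(b^2+T_i).$$
The remaining bounds now follow from (\ref{test}). \eop

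\subsection{Diagonalization.}
The equation for $l_i(u)Z$ contains the first order term $2\,l_i(u)_xZ_x$, which Lemma~\ref{l:31} does not control. We remove it by a nonlocal correction of the eigenvectors.

\begin{lemma}\label{l:32}
For each $i$ there exist a smooth row vector $\ell_i(t,x)$ and an $i$-drift $\mu_i(t,x)$ such that
\begin{equation}\label{near}
|\ell_i-l_i(u)|+|\ell_{i,x}|+|\mu_i-\lambda_i(u)|=\O(1)\,\rho_2*|u_x|,
\end{equation}
with the following property. Let $L_i\doteq\partial_t+\mu_i\partial_x-\partial_x^2$, let $\kn{\cdot}_i$ be the corresponding norm, and set $B_i\doteq L_i\ell_i$. Then every solution of (\ref{lin}) satisfies
\begin{equation}\label{diag}
L_i(\ell_iZ)=B_iZ.
\end{equation}
Moreover,
\begin{equation}\label{B}
|B_i|=\O(1)\,\rho_1*|u_x|,\qquad \kn{B_i}_i+\kn{L_iu}_i=\O(1)\delta.
\end{equation}
\end{lemma}
\pf {\bf 1.} For any $\ell$ and $\mu$, with $L=\partial_t+\mu\partial_x-\partial_x^2$, solutions of (\ref{lin}) satisfy
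$$L(\ell Z)=(L\ell)Z+\bigl[\ell(\mu-A(u))-2\ell_x\bigr]Z_x\,.$$
Thus (\ref{diag}) holds as soon as $2\ell_x=\ell(\mu-A(u))$. We require the $i$-th entry of $\ell$ to be $1$, and call $w\in\R^{n-1}$ the vector of the other entries. The $i$-th equation then says $\mu=(\ell A(u))_i$. The remaining ones become
\begin{equation}\label{ric}
w_x=H(u,w),\qquad H_j(u,w)\doteq\tfrac12\bigl[(\ell A(u))_i\,w_j-(\ell A(u))_j\bigr],\quad j\ne i.
\end{equation}
Here $H(0,w)=\Lambda w$, with $\Lambda={\rm diag}\bigl((\lambda_i^*-\lambda_j^*)/2\bigr)_{j\ne i}$. For $|w|\le1$, the function $H(u,w)-\Lambda w$ and its gradient in $w$ are $\O(1)\delta$. Inverting $\partial_x-\Lambda$ on bounded functions, the contraction principle yields, for each $t$, a solution of (\ref{ric}) on $\R$ with $|w|=\O(1)\delta$. The fixed point depends smoothly on $u(t,\cdot)$ and commutes with translations. Hence $w$ is smooth in $(t,x)$, with bounded derivatives.

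\step2 Let $w^0(u)$ correspond to $l_i(u)$, so that $H(u,w^0(u))=0$. The difference $q=w-w^0(u)$ satisfies
$$q_x=(\Lambda+\O(1)\delta)\,q-Dw^0(u)u_x\,.$$
By (\ref{dich}), $|q|=\O(1)\rho_2*|u_x|$. Since $w_x$ and $\mu-\lambda_i(u)$ are both $\O(1)|q|$, this proves (\ref{near}). As $\rho_2*|u_x|=\O(1)b$, the function $\mu$ is an $i$-drift.

\step3 Fix a point $(t,x)$, and freeze the drift at the value $\bar\mu=\mu(t,x)$. The operator $\bar L=\partial_t+\bar\mu\partial_x-\partial_x^2$ commutes with $\partial_x$. Applying it to (\ref{ric}) we find
$$(\bar Lw)_x=H_w\,\bar Lw+H_u\,(\bar\mu-A(u))u_x+\O(1)\bigl(|u_x|^2+|w_x|^2\bigr).$$
By (\ref{dich}) and (\ref{tr}),
$$|B_i(t,x)|=|\bar Lw(t,x)|\le\O(1)\int\rho_2(y)\Bigl(|\bar\mu-\lambda_i(u)|^2+T_i+|u_x|^2+|w_x|^2\Bigr)(t,x+y)\,dy.$$
The first term is estimated by (\ref{hardy}). For the last one we use $|w_x|^2=\O(1)\rho_2*|u_x|^2$ and $\rho_2*\rho_2=\O(1)\rho_1$. Hence $|B_i|=\O(1)(\rho_1*T_i+b^2)$. Finally, $L_iu=\O(1)(b^2+T_i+|u_x|^2)$ by (\ref{tr}). Thus (\ref{B}) follows from (\ref{dec}) and Lemma~\ref{l:31}. \eop

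The matrix with rows $\ell_i$ is $I+\O(1)\delta$. Every bounded solution of (\ref{lin}) has the representation
\begin{equation}\label{rep}
\ell_iZ(t)=P_{s,t}(\ell_iZ(s))+G_s(B_iZ)(t),
\end{equation}
where $P$ and $G$ refer to the drift $\mu_i$. The last term is $\O(1)\delta\sup|Z|$. In particular, $\|Z(t)\|_{\L^\infty}\le\O(1)\|Z(s)\|_{\L^\infty}$ for all $t\ge s$. In Sections~\ref{sec:4} and \ref{sec:5} we use localized forms of this argument.

\subsection{Linearly degenerate waves in the remote past.}

\begin{lemma}\label{l:33}
If $u$ is an eternal solution and the $i$-th field is linearly degenerate, then $\|v_i(t)\|_{\L^1}\to0$ as $t\to-\infty$.
\end{lemma}
\pf {\bf 1.} We use the $i$-drift $a=\lambda_i(u)$. By linear degeneracy and (\ref{dec}), $a_x=\O(1)(T_i+|u_x|^2)$, so that $\kn{a_x}=\O(1)\delta$. Let $h$ be a bounded solution of $Lh=0$ on $\R^2$. Then $h_x$ is bounded, and $\kn{h_x^2}<\infty$ because $2h_x^2=-L(h^2)$. From $Lh_x=-a_xh_x$ we get
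$$|h_x(t)|\le P_{s,t}|h_x(s)|+\O(1)\delta\sup|h_x|.$$
The average of the first term on the right over $s\in[t-T,t]$ is at most $(\kn{h_x^2}/T)^{1/2}$. Letting $T\to\infty$, we conclude that $h$ is constant.

\step2 Now let $h$ be a bounded solution of
\begin{equation}\label{hh}
h_t+\tilde\lambda_ih_x=h_{xx}
\end{equation}
on $\R^2$. Subtracting a constant, we can assume $|h|\le H\doteq\osc h$. We have $Lh=eh_x$ with $e=\O(1)|u_x|$. Hence $h_x^2\le-L(h^2)+H^2e^2$, and $\kn{h_x^2}\le2H^2$. By the Cauchy-Schwarz inequality, $\kn{eh_x}=\O(1)\sqrt\delta\,H$. The function $h-G_{-\infty}(eh_x)$ is bounded and annihilated by $L$, so it is constant by step 1. Therefore $H\le\O(1)\sqrt\delta\,H$, and $h$ is constant.

\step3 Let $v^s$ solve $v_t+(\tilde\lambda_iv)_x=v_{xx}$ for $t\geq s$, with $v^s(s)=v_i(s)$. By (\ref{src}),
$$\|v_i(t)-v^s(t)\|_{\L^1}\le\int_{-\infty}^t\|\phi_i(t')\|_{\L^1}dt'.$$
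The primitives $\int_{-\infty}^xv^s$ are uniformly bounded solutions of (\ref{hh}). Along a sequence $s\to-\infty$ they converge locally uniformly, and by step 2 the limit is constant. Hence $v^s(t)\to0$ in distributions. By lower semicontinuity, $\|v_i(t)\|_{\L^1}\le\int_{-\infty}^t\|\phi_i\|_{\L^1}dt'$, which tends to zero as $t\to-\infty$. \eop

\section{Emergence of viscous shock profiles}
\label{sec:4}

Throughout this section we assume
\begin{itemize}
\item[{\bf (H)}] {\it $u_\nu$ are solutions of (\ref{v1}) defined for $t\ge-T_\nu$, where $R_\nu\to\infty$ and $T_\nu/R_\nu\to\infty$. Moreover $u_\nu(R_\nu t,R_\nu x)\to\Pi(t,x)$ in $\L^1_{loc}(\{t<0\})$.}
\end{itemize}
We often drop the index $\nu$, and $o(\cdot)$ refers to $\nu\to\infty$. We call $\Gamma$ the half plane $\{t<0\}$ with the rays $x=\sigma_kt$ removed.

Introduce potentials $U_\nu$ and $\bar U$ by
$$U_x=u,\quad U_t=u_x-f(u),\qquad\qquad \bar U_x=\Pi,\quad\bar U_t=-f(\Pi).$$
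On compact subsets of $\{t<0\}$, the functions $R^{-1}U(Rt,Rx)$ are uniformly Lipschitz, and their gradients converge in distributions to the gradient of $\bar U$. After adding constants, we thus have
\begin{equation}\label{pot}
R^{-1}U(Rt,Rx)\to\bar U(t,x)\qquad\hbox{locally uniformly on }\{t<0\}.
\end{equation}

Genuine nonlinearity enters through the next lemma. For a given family $i$, set
$$\Delta(u,\omega)\doteq f(\omega)-f(u)-\lambda_i(u)(\omega-u).$$

\begin{lemma}\label{l:41}
Let the $i$-th field be genuinely nonlinear. Let $u,\omega^-,\omega^+$ be states of modulus at most $\delta$, with $\omega^\pm$ either equal or joined by an $i$-shock. If the segment with endpoints $\Delta(u,\omega^\pm)$ contains the origin, then $u\in\{\omega^-,\omega^+\}$.
\end{lemma}
\pf Let $\sum_\pm\theta^\pm\Delta(u,\omega^\pm)=0$, with $\theta^\pm\ge0$ and $\theta^-+\theta^+=1$. Put $e^\pm=\omega^\pm-u$, $\bar e=\sum\theta^\pm e^\pm$, and
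$${\cal N}\doteq\sum\theta^\pm|e^\pm|^2=|\bar e|^2+\theta^-\theta^+|\omega^+-\omega^-|^2.$$
By Taylor's formula,
$$(A(u)-\lambda_i(u))\bar e+\tfrac12\sum\theta^\pm D^2f(u)(e^\pm,e^\pm)=\O(1)\delta{\cal N}.$$
Multiplying by $l_j(u)$, $j\ne i$, we find $l_j\bar e=\O(1){\cal N}$. Multiplying by $l_i(u)$, and setting $Q(e)=l_iD^2f(u)(e,e)$, we find
$$Q(\bar e)+\theta^-\theta^+Q(\omega^+-\omega^-)=\sum\theta^\pm Q(e^\pm)=\O(1)\delta{\cal N}.$$
By genuine nonlinearity $Q(r_i)\ne0$. Up to a change of sign, $Q(e)\ge c_0|e|^2-\O(1)\sum_{j\ne i}|l_je|^2$, where $c_0>0$ depends only on $f$. Moreover $l_j(\omega^+-\omega^-)=\O(1)\delta|\omega^+-\omega^-|$ for $j\ne i$. Hence $c_0{\cal N}\le\O(1)(\delta{\cal N}+{\cal N}^2)$. Since ${\cal N}\le4\delta^2$, this forces ${\cal N}=0$. \eop

Let $\Omega'\Subset\Omega''\Subset\Omega\Subset\{t<0\}$ be concentric discs. Fix $h>0$ so small that, for every $(t,x)\in\Omega'$, the rectangle $[t-h,t]\times[x-(K+1)h,\,x+(K+1)h]$ lies in $\Omega''$. Given a family $i$ and arbitrary points $(t_\nu,x_\nu)\in R\Omega'$, define
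$$\Av F\doteq\frac1{hR}\,G_{t_\nu-hR}F(t_\nu,x_\nu),$$
using the drift $\mu_i$. This is the integral of $F$ with respect to a probability measure. Comparison with the upper solutions $e^{Kt\pm x}$ shows that the mass outside $R\Omega''$ is at most $2e^{-hR}$.

Let $Z=Z_\nu$ be uniformly bounded solutions of (\ref{lin}), and set
$$m(\Omega)\doteq\limsup_{\nu\to\infty}\ \sup_{R\Omega}|Z|.$$
Averaging (\ref{rep}) over $s\in[t_\nu-hR,t_\nu]$ and using (\ref{B}), we obtain
\begin{equation}\label{av}
|\ell_iZ(t_\nu,x_\nu)|\le\O(1)\,\Av|Z|+\O(1)\,\delta\,m(\Omega)+o(1).
\end{equation}
Notice that the factors $\O(1)$ do not depend on the discs.

\begin{lemma}\label{l:42}
Let the $i$-th field be genuinely nonlinear. Assume that on $\Omega$ the pattern $\Pi$ is either a constant $\omega^-=\omega^+$, or a single $i$-shock with states $\omega^\pm$. Then
$$\Av\Bigl({\rm dist}\bigl(u,\{\omega^-,\omega^+\}\bigr)+|u_x|\Bigr)\to0.$$
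\end{lemma}
\pf {\bf 1.} By Lemma~\ref{l:31}, $\Av(b^2+|u_x|^2)=\O(1)/(hR)$. Hence $\Av(b+|u_x|)\to0$.

Let $\bar\sigma$ be the speed of the shock (any number, if $\omega^-=\omega^+$). Define
$$V(t,x)\doteq x\omega^--tf(\omega^-)+(\omega^+-\omega^-)\varphi(x-\bar\sigma t),\qquad\varphi(z)\doteq\tfrac12\bigl(z+\sqrt{z^2+R}\bigr).$$
By (\ref{pot}), after adding a constant, the function $Y=U-V$ is $o(R)$ uniformly on $R\Omega$. Its derivative $Y_x$ is bounded. We have $L_iU=\mu_iu-f(u)$ and $0\le\varphi''\le R^{-1/2}$. With $\theta=\varphi'\in[0,1]$, the Rankine-Hugoniot equations give
\begin{equation}\label{LY}
L_iY=(1-\theta)\Delta(u,\omega^-)+\theta\Delta(u,\omega^+)+\O(1)b+o(1).
\end{equation}

\step2 Let $\chi$ be a fixed cutoff, supported in $\Omega$ and equal to $1$ on $\Omega''$, evaluated at $(t/R,x/R)$. For any fixed smooth vector field $\psi$ we have
$$L_i\bigl(\psi(u)\cdot\chi Y\bigr)=\chi\,\psi(u)\cdot L_iY+\bigl(L_i\psi(u)\bigr)\cdot\chi Y-2\,\psi(u)_x\cdot(\chi Y)_x+o(1).$$
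Apply $\Av$. The left hand side tends to zero, because $|\Av L_iF|\le2\sup|F|/(hR)$ and $\chi Y=o(R)$. So does the second term on the right, because $\kn{L_i\psi(u)}_i$ is bounded, by Lemmas~\ref{l:31} and \ref{l:32}. The third term tends to zero by step 1. Therefore
\begin{equation}\label{mult}
\Av\bigl(\psi(u)\cdot L_iY\bigr)\to0.
\end{equation}
Since $L_iY$ is bounded, by uniform approximation (\ref{mult}) holds for every continuous $\psi$.

\step3 Choose $\psi(u)$ to be the point closest to the origin on the segment with endpoints $\Delta(u,\omega^\pm)$. This is a continuous function of $u$, and $\psi\cdot z\ge|\psi|^2$ for every point $z$ of the segment. By (\ref{LY})-(\ref{mult}), $\Av|\psi(u)|^2\to0$. By Lemma~\ref{l:41}, on the compact ball $|u|\le\delta$ the function $\psi$ vanishes only at $\omega^\pm$. The result follows. \eop

\begin{lemma}\label{l:43}
Assume {\bf (H)}. Assume also that, for every linearly degenerate family $i$ and every compact ${\cal K}\subset\Gamma$,
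\begin{equation}\label{nocon}
\sup_t\int_{\{x;\ (t,x)\in R{\cal K}\}}|v_i(t,x)|\,dx\to0.
\end{equation}
Then
\begin{equation}\label{unif}
u_\nu(R_\nu t,R_\nu x)\to\Pi(t,x)\qquad\hbox{locally uniformly on }\Gamma.
\end{equation}
\end{lemma}
\pf Let $\Omega\Subset\Gamma$, let $\omega$ be the value of $\Pi$ on $\Omega$, and take $Z=u-\omega$. If the $i$-th field is genuinely nonlinear, (\ref{av}) and Lemma~\ref{l:42} give $|\ell_iZ|\le\O(1)\delta\,m(\Omega)+o(1)$ on $R\Omega'$.

Let the $i$-th field be linearly degenerate. By (\ref{dec}),
$$\bigl|l_i(\omega)Z_x\bigr|\le\O(1)|v_i|+\O(1)\bigl(|Z|+|Z_x|\bigr)T_i\,.$$
Interior estimates for (\ref{lin}) give $|Z|+|Z_x|\le\O(1)m(\Omega)+o(1)$ on $R\Omega''$. Consider a horizontal segment of length $hR$ centered at a point of $R\Omega'$. By (\ref{src}) and (\ref{nocon}), the oscillation of $l_i(\omega)Z$ on this segment is at most $\O(1)\delta\,m(\Omega)+o(1)$. By (\ref{pot}), its mean value tends to zero. Hence $|l_i(\omega)Z|\le\O(1)\delta\,m(\Omega)+o(1)$ on $R\Omega'$.

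Combining the $n$ components, for $\delta$ small we obtain $m(\Omega')\le\frac12m(\Omega)$. This holds for every pair of concentric discs. Inserting $j-1$ discs between $\Omega'$ and $\Omega$, we get $m(\Omega')\le2^{-j}m(\Omega)$ for all $j$. Thus $m(\Omega')=0$. \eop

\begin{lemma}\label{l:44}
Assume {\bf (H)} and (\ref{unif}). Then there exist $\gamma^\nu=-\sigma R_\nu+o(R_\nu)\in\R^N$ such that
\begin{equation}\label{prof}
\sup_{|x|\le4KR_\nu}\bigl|u_\nu(-R_\nu,x)-S[\gamma^\nu](x)\bigr|\to0.
\end{equation}
\end{lemma}
\pf {\bf 1.} Let $\Omega$ be a small disc centered at $(-1,-\sigma_k)$, and take $Z=g_k$. We claim that $\Av|g_k|\to0$ for each family $i$. For $i=i_k$ this follows from Lemma~\ref{l:42}.

Let $i\ne i_k$, and fix $\eta>0$. By (\ref{unif}) and interior estimates, $g_k\to0$ uniformly on the part of $R\Omega''$ outside the strip $\Sigma=\{|x-\sigma_kt|\le\eta R\}$. Moreover $\mu_i-\sigma_k$ has constant sign and modulus at least $\beta$. Apply (\ref{test}) to $H((x-\sigma_kt)/(\eta R))$, where $H$ is smooth, constant near $\pm\infty$, with $(\mu_i-\sigma_k)H'\le0$ everywhere and $|H'|\ge1$ on $[-1,1]$. On a time interval of length $hR$, this gives $\Av{\bf 1}_\Sigma\le\O(1)\eta/h+o(1)$. Since $\eta$ is arbitrary, the claim follows.

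By (\ref{av}) we again have $m(\Omega')\le\frac12m(\Omega)$. As before, $g_k\to0$ uniformly on $R\Omega'$.

\step2 Put $w_\nu=u_\nu(-R,\cdot)$ and $I_\nu=\{|x+\sigma_kR|\le\eta R\}$, with $\eta>0$ small and fixed. By step 1, for any $x_\nu\in I_\nu$ a subsequence of $w_\nu(x_\nu+\cdot)$ converges in $\C^1_{loc}$ to a solution of (\ref{ode}). The limit is $\omega_{k-1}$, $\omega_k$, or a translate of $S_k$.

By (\ref{unif}), the component $w_\nu^{i_k}$ crosses the level $S_k^{i_k}(0)$ in $I_\nu$, and only at points $-\sigma_kR+o(R)$. If the $x_\nu$ are such points, the limit is $S_k$ itself. By Lemma~\ref{l:21}, for large $\nu$ all crossings are transversal and have the same direction. Hence there is only one crossing, which we call $\gamma_k^\nu$.

Let $x_\nu\in I_\nu$ with $|x_\nu-\gamma_k^\nu|\to\infty$. The limit of $w_\nu(x_\nu+\cdot)$ cannot be a translate of $S_k$, since this would produce a second crossing. For the same reason it equals $\omega_{k-1}$ if $x_\nu<\gamma^\nu_k$, and $\omega_k$ if $x_\nu>\gamma^\nu_k$. Hence $w_\nu-S_k(\cdot-\gamma_k^\nu)\to0$ uniformly on $I_\nu$. Outside these $N$ intervals, (\ref{prof}) follows from (\ref{unif}). \eop

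\section{Persistence of approaching viscous shocks}
\label{sec:5}

Fix a pattern $\Pi$, and choose $\kappa>0$ so that, for all $i$ and $k$,
$$20\kappa\le\sigma_k-\sigma_{k+1},\qquad\qquad 20\kappa\le|\lambda_i(\omega_j)-\sigma_k|\quad\hbox{for }j=k-1,k.$$
Given $D\ge1$ and $p\in\R^N$ with $\gap(p)\ge20D$, for $t\le0$ we define
$$d(t)\doteq D-\kappa t,\qquad\zeta_k(t,x)\doteq\frac{x-p_k-\sigma_kt}{d(t)},\qquad\Omega(a)\doteq\bigl\{(t,x)\,;~|\zeta_k|\ge a\hbox{ for all }k\bigr\}.$$
Notice that $\zeta_k-\zeta_{k+1}\ge20$. Hence $\Omega(1)$ consists of $N+1$ sectors, numbered from left to right by $j=0,\ldots,N$. On the $j$-th sector we set $y\doteq u-\omega_j$. We measure the error by $y$ away from the shocks, and by $g_k$ near them:
$$E(t)\doteq\max\Bigl\{\sup_{x:\,(t,x)\in\Omega(4)}|y(t,x)|,\quad\max_k\sup_{x:\,|\zeta_k|\le7}|g_k(t,x)|\Bigr\}.$$
The point of the next lemma is that its constants do not depend on $t_0$.

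\begin{lemma}\label{l:51}
There exist $\eta_0,T,D_0,C,c>0$ with the following property. Let $D\ge D_0$, $t_0<0$, and let $u$ be a solution of (\ref{v1}) defined for $t\ge t_0-T-\hat t$. If $|y|\le\eta_0$ on $\Omega(1)$ for $t\in[t_0-T,0]$, then
$$E(0)\le C\Bigl(\sup_{t_0-T\le t\le t_0}E(t)+e^{-cD}\Bigr).$$
\end{lemma}
\pf With $c\in\,]0,\kappa]$ small, set
$$E_0\doteq\sup_{[t_0-T,t_0]}E+e^{-cD},\qquad E^*\doteq\sup_{[t_0-T,0]}E+e^{-cD}.$$
We denote by $\theta$ any quantity which can be made as small as we like by choosing $T$ large and $\eta_0$ small, and then $D_0$ large. The constants $C,c$ below do not depend on these choices, so that $C\theta$ is again of the form $\theta$. Our goal is the inequality
\begin{equation}\label{goal}
E^*\le CE_0+\bigl(\O(1)\delta+\theta\bigr)E^*,
\end{equation}
which implies the lemma.

\step1 {\it Estimates between the shocks.} On each of the two intervals where $1\le|\zeta_k|\le7$, by (\ref{gk}) we have
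$$y_x=\bigl(A(\omega_j)-\sigma_k+\O(1)\eta_0\bigr)y-g_k\,.$$
The matrix $A(\omega_j)-\sigma_k$ is diagonalizable, with real nonzero eigenvalues. Cut off $y$ near the endpoints and argue as in (\ref{dich}), now with constants depending on $\Pi$. This yields
\begin{equation}\label{y2}
|y|\le C\bigl(E(t)+e^{-cD}\bigr)\qquad\hbox{on }\Omega(2).
\end{equation}

Next, if $|u-\omega_j|\le H\le\eta_0$ on a rectangle $[t-T,t]\times[x-T,x+T]$, then $|u_x|+|u_{xx}|\le\theta H$ at $(t,x)$. Otherwise, letting $T\to\infty$ and $H\to0$, translates of $(u-\omega_j)/H$ would converge to a nonconstant bounded solution of $z_t+A(\omega_j)z_x=z_{xx}$ on $\{t\le0\}$. This contradicts the Liouville theorem for the heat equation.

For $D$ large, the rectangle attached to a point of $\Omega(a+1)$ lies in $\Omega(a)$, for $a=1,2$. Hence, for $t\ge t_0$, we have $|u_x|\le\theta$ on $\Omega(2)$, and therefore $\rho_1*|u_x|\le\theta$ on $\Omega(3)$. By (\ref{y2}) and Lemma~\ref{l:32}, on the $j$-th sector of $\Omega(3)$ we get
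\begin{equation}\label{small}
|u_x|+|u_{xx}|\le\theta E^*,\qquad|B_i|+|\ell_{i,x}|+|\ell_i-l_i(\omega_j)|+|\mu_i-\lambda_i(\omega_j)|\le\theta.
\end{equation}
Consequently, on the part of this sector where $3\le|\zeta_k|\le10$,
\begin{equation}\label{match}
\bigl|\ell_ig_k-(\lambda_i(\omega_j)-\sigma_k)\,\ell_iy\bigr|+|(\ell_ig_k)_x|+|(\ell_iy)_x|\le\theta E^*.
\end{equation}
In the rest of the proof, all functions and norms are considered for $t\in[t_0,0]$.

\step2 {\it Cutoffs.} Let $\chi^-,\chi^+$ be smooth nondecreasing functions, which rise from $0$ to $1$ on $[-8,-7]$ and on $[7,8]$ respectively. Set $\chi_k\doteq\chi^-(\zeta_k)-\chi^+(\zeta_k)$. We compute
$$L_i\,\chi^\pm(\zeta_k)=(\chi^\pm)'\,\frac{\mu_i-\sigma_k+\kappa\zeta_k}{d}-\frac{(\chi^\pm)''}{d^2}\,.$$
By (\ref{small}), on the support of $(\chi^\pm)'$ the numerator $\mu_i-\sigma_k+\kappa\zeta_k$ has constant sign and modulus at least $10\kappa$. The last term has norm at most $\O(1)\int_{-\infty}^0d^{-2}dt\le\theta$. By (\ref{test}), the first term on the right has norm at most $1+\theta$. Hence, for all $i$ and $k$,
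\begin{equation}\label{cut}
\kn{L_i\chi_k}_i\le3,\qquad\kn{\chi_{k,x}}_i\le C.
\end{equation}

\step3 {\it The $i$-th component near an $i$-shock.} Let $i=i_k$. By (\ref{diag}),
$$L_i(\chi_k\,\ell_ig_k)=\chi_kB_ig_k+(L_i\chi_k)\,\ell_ig_k-2\chi_{k,x}(\ell_ig_k)_x\,.$$
By the definition of $E$ and (\ref{match}), $g_k=\O(1)E^*$ on the support of $\chi_k$. Since $\lambda_i(\omega_j)-\sigma_k=\O(1)\delta$, (\ref{match}) also gives $|\ell_ig_k|\le(\O(1)\delta+\theta)E^*$ for $7\le|\zeta_k|\le8$. At time $t_0$ we have $|\chi_k\ell_ig_k|\le CE_0+\theta E^*$. Using (\ref{B}), (\ref{match}) and (\ref{cut}), we conclude that
\begin{equation}\label{own}
|\ell_{i_k}g_k|\le CE_0+(\O(1)\delta+\theta)E^*\qquad\hbox{for }|\zeta_k|\le7.
\end{equation}

\step4 {\it The $i$-th component away from the $i$-shocks.} Fix $i$. Define weights by $\alpha_0=1$ and
$$\alpha_k=\alpha_{k-1}\quad\hbox{if }i_k=i,\qquad\qquad\alpha_k'\doteq\frac{\alpha_k}{\lambda_i(\omega_k)-\sigma_k}=\frac{\alpha_{k-1}}{\lambda_i(\omega_{k-1})-\sigma_k}\quad\hbox{if }i_k\ne i.$$
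Since $\alpha_k/\alpha_{k-1}=1+\O(1)|\omega_k-\omega_{k-1}|$, all the $\alpha_k$ lie in $[1/2,2]$, whatever the number of shocks. Moreover $\alpha_k'$ and $1/\alpha_k'$ are $\O(1)$. On the domain
$$\Sigma_i\doteq\bigl\{(t,x)\,;~t_0\le t\le0,\quad|\zeta_k|\ge3\ \hbox{ whenever }i_k=i\bigr\}$$
consider the function
$$Y_i\doteq\sum_{i_k\ne i}\chi_k\,\alpha_k'\,\ell_ig_k+\Bigl(1-\sum_{i_k\ne i}\chi_k\Bigr)\alpha_j\,\ell_iy,$$
where $j$ is the index of the sector. The weights were chosen so that, by (\ref{match}), the difference $\alpha_k'\ell_ig_k-\alpha_j\ell_iy$ and its $x$-derivative are bounded by $\theta E^*$ for $3\le|\zeta_k|\le10$. From (\ref{diag}) we thus obtain
$$|L_iY_i|\le F+\theta E^*\sum_{i_k=i}{\bf 1}_{\{|\zeta_k|\le4\}},\qquad F\doteq\O(1)E^*|B_i|+\theta E^*\sum_{i_k\ne i}\bigl(|L_i\chi_k|+|\chi_{k,x}|\bigr).$$
The characteristic functions account for the term $B_iy$ outside $\Omega(4)$, which is estimated by (\ref{y2})-(\ref{small}). By (\ref{B}) and (\ref{cut}), $\kn F_i\le(\O(1)\delta+\theta)E^*$.

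To handle the lateral boundary of $\Sigma_i$, for $i_k=i$ we introduce the barrier
$$\Phi_k\doteq\exp\Bigl\{-c\bigl(|x-p_k-\sigma_kt|-4d(t)\bigr)\Bigr\}.$$
It satisfies
$$L_i\Phi_k=c\bigl[(\sigma_k-\mu_i)\,{\rm sign}\,\zeta_k-4\kappa-c\bigr]\Phi_k\,.$$
By the Lax inequalities and (\ref{small}), $L_i\Phi_k\ge c\kappa\Phi_k$ for $3\le|\zeta_k|\le10$. For $|\zeta_k|\ge10$ we have $|L_i\Phi_k|\le Ce^{-6cd(t)}$. Furthermore, $\Phi_k\ge1$ for $|\zeta_k|\le4$, and $\Phi_k\ge e^{cD}$ for $|\zeta_k|=3$.

On the lateral boundary of $\Sigma_i$ one has $|Y_i|=\O(1)\eta_0\le1$. At time $t_0$, by (\ref{y2}) and (\ref{match}), $|Y_i|\le CE_0+\theta E^*$. The scalar maximum principle on $\Sigma_i$ therefore gives
$$|Y_i|\le CE_0+\theta E^*+G_{t_0}F+\bigl(e^{-cD}+\theta E^*\bigr)\Bigl(\sum_{i_k=i}\Phi_k+C\int_{-\infty}^te^{-6cd(s)}ds\Bigr).$$
Since $\Phi_k\le1$ for $|\zeta_k|\ge4$, we conclude that
\begin{equation}\label{other}
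|Y_i|\le CE_0+(\O(1)\delta+\theta)E^*\qquad\hbox{if }|\zeta_k|\ge4\hbox{ whenever }i_k=i.
\end{equation}

\step5 Where $|\zeta_k|\le7$, the component $\ell_{i_k}g_k$ is bounded by (\ref{own}), and the other components $\ell_ig_k=Y_i/\alpha_k'$ are bounded by (\ref{other}). On $\Omega(4)$ we have $|Y_i-\alpha_j\ell_iy|\le\theta E^*$, so that (\ref{other}) bounds all components of $y$. This proves (\ref{goal}). \eop

The next lemma converts a bound on $E(0)$ into a bound on the distance from a superposition of profiles.

\begin{lemma}\label{l:52}
If $\eta'\doteq\|u(0)-S[p]\|_{\L^\infty}$ is small enough and $D$ is large enough, there exists $q\in\R^N$ such that
$$|q-p|\le C\bigl(\eta'+e^{-cD}\bigr),\qquad\|u(0)-S[q]\|_{\L^\infty}\le C\bigl(E(0)+e^{-cD}\bigr).$$
\end{lemma}
\pf Since $(S_k^{i_k})'(0)\ne0$, we can choose $q$ satisfying the first bound, with $u^{i_k}(0,q_k)=S_k^{i_k}(0)$ for all $k$. On $I=[p_k-7D,\,p_k+7D]$, the function $z=u(0,\cdot)-S_k(\cdot-q_k)$ satisfies
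$$z'=\bigl(A(S_k(\cdot-q_k))-\sigma_k+\O(1)|z|\bigr)z-g_k,\qquad z^{i_k}(q_k)=0.$$
Here $|z|\le C(\eta'+e^{-cD})$ on $I$, while $|z|\le E(0)+Ce^{-cD}$ on $\partial I$. It suffices to show that
$$\sup_I|z|\le C\Bigl(\sup_I|g_k|+\max_{\partial I}|z|\Bigr).$$
Suppose this fails along a sequence with $\eta'\to0$ and $D,C\to\infty$. Divide $z$ by $\sup_I|z|$, and let $\bar x$ be a point where the supremum is attained. We pass to a subsequence. If $\bar x-q_k$ stays bounded, the limit of $z(q_k+\cdot)$ contradicts Lemma~\ref{l:21}. Otherwise, the limit of $z(\bar x+\cdot)$ is a nonzero solution of $z'=(A(\omega_j)-\sigma_k)z$, with $j\in\{k-1,k\}$. It is either bounded on the whole line, or vanishes at the endpoint of a half line. Both cases are impossible. \eop

We can now follow the shocks until two of them come within a fixed distance.

\begin{lemma}\label{l:53}
There exist $c,M,M'>0$ such that the following holds for all sufficiently small $\eta_*$ and large $D_*$. Let $u$ be a solution for $t\ge0$, with
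$$\|u(0)-S[p^0]\|_{\L^\infty}\le\eta,\qquad0<\eta\le\eta_*,\qquad\gap(p^0)\ge D_*.$$
Set $e(p)\doteq\eta+e^{-c\gap(p)}$. Then there are points $p^1,p^2,\ldots$, defined up to the first index $m_*$ for which $\gap(p^{m_*})<D_*$, such that
\begin{align}
\|u(m)-S[p^m]\|_{\L^\infty}&\le M\,e(p^m),&&m\le m_*,\label{p1}\\
|p^{m+1}-p^m-\sigma|&\le M'e(p^m)\le\kappa,&&m<m_*.\label{p2}
\end{align}
If $N\le1$, the sequence does not stop.
\end{lemma}
\pf {\bf 1.} Let $c'$ be a common value for the exponents in (\ref{short}), in Lemmas~\ref{l:51}-\ref{l:52}, and in the decay of the profiles. Take $c=c'/20$. We will choose first $M$, then $M'$. Finally we take $e_*\doteq\eta_*+e^{-cD_*}$ so small that $(1+M+M')e_*$ meets all the smallness requirements below. Observe that, by (\ref{p2}), each distance $p^m_{k+1}-p^m_k$ decreases by at least $\kappa$ at each step.

Fix an integer $T_0\ge T+\hat t+1$, with $T$ as in Lemma~\ref{l:51}. For $m\le T_0$, as long as the sequence has not stopped, set $p^m=p^0+\sigma m$. For these indices (\ref{p1}) follows from (\ref{short}), if $M$ is large.

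\step2 Assume that $p^0,\ldots,p^m$ have been constructed, with $m\ge T_0$ and all gaps at least $D_*$. Put $p=p^m+\sigma$ and $D=\gap(p)/20$. If $N\le1$, take instead any $D\ge D_*$ with $e^{-c'D}\le\eta$. We apply Lemma~\ref{l:51} with the origin of time moved to $m+1$, and with $t_0$ corresponding to the time $T_0$.

To check its hypothesis, let $t\in[j,j+1]$, with $j\le m$. By (\ref{p2}),
\begin{equation}\label{drift}
\bigl|p^j+\sigma(t-j)-p-\sigma(t-m-1)\bigr|\le\kappa(m-j)\le\kappa(m+1-t).
\end{equation}
Hence the points of $\Omega(1)$ lie at distance at least $D$ from the centers $p^j+\sigma(t-j)$, on the appropriate side. By (\ref{p1}) and (\ref{short}), $|y|\le C(M+1)e_*\le\eta_0$ on $\Omega(1)$.

For $t\in[T_0-T,T_0]$, by (\ref{short}) the $\C^1$ distance between $u(t)$ and $S[p^0+\sigma t]$ is at most $Ce(p^0)\le Ce(p)$. In view of (\ref{drift}), on this interval we have $E\le Ce(p)$. Lemma~\ref{l:51} now gives $E\le Ce(p)$ at time $m+1$, with a constant $C$ independent of $m$, $M$ and $M'$.

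\step3 By (\ref{short}), $\|u(m+1)-S[p]\|_{\L^\infty}\le C(M+1)e(p^m)$. Lemma~\ref{l:52} provides $p^{m+1}$ with
$$|p^{m+1}-p|\le C(M+1)e(p^m)\le1,\qquad\|u(m+1)-S[p^{m+1}]\|_{\L^\infty}\le C\,e(p^{m+1}).$$
Again $C$ is independent of $m$, $M$ and $M'$. Choosing $M\ge C$ and $M'=C(M+1)$, the induction is complete. \eop

To combine this with Section~\ref{sec:4}, we modify the solutions far away. In the setting of Lemma~\ref{l:44}, let $\tilde u_\nu$ be the solution for $t\ge-R_\nu$ with initial data
\begin{equation}\label{trunc}
\tilde u_\nu(-R_\nu,x)=\begin{cases}u_\nu(-R_\nu,x)&\hbox{if }|x|\le4KR_\nu,\\ S[\gamma^\nu](x)&\hbox{otherwise.}\end{cases}
\end{equation}
This increases the bound on the total variation only by a factor $\O(1)$. For large $\nu$, Lemma~\ref{l:53} applies to $\tilde u_\nu$, starting at time $-R_\nu$, with $p^0=\gamma^\nu$ and $\eta=\eta_\nu\to0$. By (\ref{speed}),
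\begin{equation}\label{same}
\sup_{|t|\le R_\nu,\ |x|\le KR_\nu}|\tilde u_\nu-u_\nu|\to0.
\end{equation}

\section{Proof of Theorem~\ref{t:1}}
\label{sec:6}

\step1 {\it Existence.} For $s$ large and negative, let $W^{(s)}$ be the solution with data $S[p+\sigma s]$ at time $s$. It takes values in $\D(C_0\delta_0)$, with $C_0=\O(1)$. The error formula for Lipschitz semigroups \cite[Chapter 2]{B} bounds the $\L^1$ distance between an approximate and an exact solution by $\O(1)$ times the time integral of the $\L^1$ norm of the residual. By (\ref{res}),
$$\bigl\|W^{(s)}(t)-S[p+\sigma t]\bigr\|_{\L^1}\le C_p\,e^{ct},\qquad s\le t\le0.$$
Together with (\ref{stab}), this gives $\|W^{(s)}(t)-W^{(s')}(t)\|_{\L^1}\le C_pe^{cs'}$ for $s\le s'\le\min\{t,0\}$. Hence, as $s\to-\infty$, $W^{(s)}$ converges to an eternal solution $W_p$ satisfying (\ref{Wp}). By (\ref{stab}), this property determines $W_p$ uniquely. It also shows that different values of $p$ give different solutions, and that
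\begin{equation}\label{transl}
W_p(t-t',x-x')=W_{\tilde p}(t,x),\qquad\tilde p_k=p_k+x'-\sigma_kt'.
\end{equation}
For $N=2$, since $\sigma_1\ne\sigma_2$, every $W_p$ is thus a translate of $W_0$, by a vector depending linearly on $p$.

\step2 {\it A criterion.} Let $W$ be an eternal solution. Assume that, for all large integers $j$, there exist $q^j\in\R^N$ such that
\begin{equation}\label{crit}
\|W(-j)-S[q^j]\|_{\L^\infty}+|q^j-q^{j+1}-\sigma|\le Ce^{-cj}.
\end{equation}
We claim that $W=W_p$, where $p=\lim(q^j+\sigma j)$. Indeed, this limit is attained at an exponential rate, so that $\|W(-j)-S[p-\sigma j]\|_{\L^\infty}\le Ce^{-cj}$. Let $w^j$ be the solution whose data at time $-j$ equal $W(-j)$ for $|x|\le2Kj$, and $S[p-\sigma j]$ elsewhere. By (\ref{speed}), $w^j\to W$ locally uniformly. By (\ref{stab}), $\|w^j(t)-W^{(-j)}(t)\|_{\L^1}\le Cje^{-cj}\to0$. This proves the claim.

\step3 Let now $W$ satisfy (\ref{down}). Then {\bf (H)} holds with $u_\nu=W$ and $R_\nu=\nu$, and (\ref{nocon}) holds by Lemma~\ref{l:33}. Lemmas~\ref{l:43} and \ref{l:44} provide $\gamma^\nu=-\sigma\nu+o(\nu)$ satisfying (\ref{prof}). Let $\tilde u_\nu$ be as in (\ref{trunc}), and call $q^{\nu,j}$ the point given by Lemma~\ref{l:53} at time $-j$.

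We claim that there exist $J$ and $C$ such that, for all large $\nu$ and all $J\le j\le\nu$, the point $q^{\nu,j}$ is defined and
\begin{equation}\label{id}
|q^{\nu,j}-\gamma^j|\le C.
\end{equation}
Suppose that $q^{\nu,j}$ is defined for some $j\ge J$, as is the case for $j=\nu$. We use (\ref{prof}) at time $-j$, together with (\ref{p1}) and (\ref{same}). If $\eta_*$ is small and $D_*,J,\nu$ are large, the functions $S[q^{\nu,j}]$ and $S[\gamma^j]$ are as close as we like, uniformly for $|x|\le Kj$. The oscillation of $S[\gamma^j]$ on $[\gamma^j_k-1,\gamma^j_k+1]$ is bounded below. Hence the same holds for $S[q^{\nu,j}]$, and one of the components of $q^{\nu,j}$ lies within a distance $C$ of $\gamma_k^j$. The $N$ points $\gamma_k^j$ are at least $cj$ apart, and both vectors have increasing components. This proves (\ref{id}). In turn, (\ref{id}) gives $\gap(q^{\nu,j})\ge cj-2C\ge D_*$, so that the next point is defined. The claim follows by induction.

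\step4 By (\ref{id}), along a subsequence we have $q^{\nu,j}\to q^j$ for every $j\ge J$, and $\gap(q^j)\ge cj-2C$. Moreover $\eta_\nu\to0$, and $\tilde u_\nu\to W$ locally uniformly. Passing to the limit in (\ref{p1})-(\ref{p2}) we obtain (\ref{crit}). By step 2, $W=W_p$. \eop

\section{Proof of Theorems~\ref{t:2} and \ref{t:3}}
\label{sec:7}

By \cite{BB}, $u^\ve\to u$ in $\L^1_{loc}$, and $|\Pi|=\O(1)\delta_1$. We can choose $\bar\ve(r)\in\,]0,r^2]$ so small that, whenever $r_\nu\to0$ and $\ve_\nu\le\bar\ve(r_\nu)$, the functions
$$u_\nu(t,x)\doteq u^{\ve_\nu}(\tau+\ve_\nu t,\,\xi+\ve_\nu x),\qquad R_\nu\doteq r_\nu/\ve_\nu,$$
satisfy {\bf (H)}. We call such sequences {\it admissible}. If all fields are genuinely nonlinear, Lemma~\ref{l:43} yields (\ref{unif}). If (\ref{U}) is assumed instead, we obtain (\ref{unif}) by exhausting $\Gamma$ with compact sets and decreasing $\bar\ve(r)$. In both cases Lemma~\ref{l:44} applies. We denote by $p^m$ the points given by Lemma~\ref{l:53} for the solution $\tilde u_\nu$ in (\ref{trunc}), at the times $m-R$.

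To define $(\tau_\ve,\xi_\ve)$ for all small $\ve$, we fix a function $r(\ve)\to0$ with $\ve\le\bar\ve(r(\ve))$, and perform the constructions below with $r=r(\ve)$. A point at distance $\O(1)R$ from the origin corresponds to a point at distance $\O(1)r$ from $(\tau,\xi)$.

\subsection{Points of continuity and points on a single shock.}
\label{s:71}
Let $N\le1$. Then $e(p^m)=\eta_\nu\to0$ for all $m$. By (\ref{p1}) and (\ref{short}), for every $t\ge-R$ the function $\tilde u_\nu(t,\cdot)$ lies within $C\eta_\nu$ of the constant $\omega_0$ if $N=0$, and of a translate of $S_1$ if $N=1$. By (\ref{same}), the suprema in (\ref{N0}) and (\ref{N1}) tend to zero along every admissible sequence. This proves (\ref{N0}) and (\ref{N1}), since their failure would be witnessed by an admissible sequence.

For $N=1$, let $m=\lfloor R\rfloor$ and $(t_\nu,x_\nu)=(m-R,\,p^m)$. By (\ref{p2}), $x_\nu=o(R)$, and $p^{m-j}-x_\nu\to-\sigma_1j$ for each fixed $j$. Using (\ref{short}) and (\ref{same}), we get $u_\nu(t_\nu+t,x_\nu+x)\to S_1(x-\sigma_1t)$, uniformly on bounded sets. This completes the proof of (i) and (ii).

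\subsection{Points where shocks collide.}
\step1 Let $N\ge2$. The distances between the shocks decrease by at least $\kappa$ at each step. Hence $m_*\le CR$ and
\begin{equation}\label{gaps}
\gap(p^{m_*-j})\ge\kappa j,\qquad1\le j\le m_*.
\end{equation}
Summing (\ref{p2}), we obtain $|p^m-p^0-\sigma m|\le C(\eta_\nu R+1)$. Thus $p^m=\sigma(m-R)+o(R)$, uniformly in $m\le m_*$. Since $\gap(p^{m_*})$ is bounded and the speeds $\sigma_k$ are distinct, it follows that $m_*-R=o(R)$ and $p^{m_*}=o(R)$.

Choose $k$ with $p^{m_*}_{k+1}-p_k^{m_*}<D_*$, and define
$$(t_\nu,x_\nu)\doteq(m_*-R,\ p_k^{m_*}),\qquad V_\nu(t,x)\doteq u_\nu(t_\nu+t,\,x_\nu+x).$$

\step2 Along a subsequence, $k$ is constant, $V_\nu$ converges to an eternal solution $W$, and each component of $p^{m_*-j}-(x_\nu,\ldots,x_\nu)$ has a limit in $[-\infty,+\infty]$, for every $j\ge1$. The components with a finite limit form a block of consecutive indices. This block contains $k$ and $k+1$, and by (\ref{p2}) it does not depend on $j$. Call $\Pi'$ the pattern formed by these shocks, and $q^j$ the vector of the finite limits.

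Passing to the limit in (\ref{p1})-(\ref{p2}), and using (\ref{same}) and (\ref{gaps}), we find that $W$ satisfies (\ref{crit}) for the pattern $\Pi'$. Hence $W$ is one of the solutions $W_p$ associated with $\Pi'$. This proves (iv).

\step3 If $N=2$, then $\Pi'=\Pi$. Moreover $|q^1|\le C$, and hence $|p|\le C$, with a constant independent of the subsequence. By (\ref{transl}), every limit of the $V_\nu$ is a translate of $W_0$ by a vector in a fixed compact set. Fix a metric for locally uniform convergence. For each $\ve$, correct the point $(t_\nu,x_\nu)$ by a vector in this compact set which minimizes the distance between the recentered solution and $W_0$. The corrected family converges to $W_0$. This proves (iii), and completes the proof of Theorem~\ref{t:2} and of Theorem~\ref{t:3}(i).

\subsection{A single shock in the presence of linearly degenerate fields.}
It remains to prove Theorem~\ref{t:3}(ii). We move along the shock to a place where (\ref{nocon}) holds.

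\step1 Consider an admissible sequence. Choose $h=h_\nu\to0$ so slowly that $h^2R\to\infty$ and
\begin{equation}\label{slow}
h^{-4}\int_{-3}^{-1/2}\int_{|x|\le3K}\bigl|u_\nu(Rt,Rx)-\Pi(t,x)\bigr|\,dx\,dt\to0.
\end{equation}
Put $X=4KhR$. If the $i$-th field is linearly degenerate, then $i\ne i_1$, so that $\tilde\lambda_i-\sigma_1$ has constant sign and modulus at least $\beta$. Test (\ref{kato}) with $H((x-\sigma_1t)/X)$, where $H\ge0$ is smooth, constant near $\pm\infty$, with $(\tilde\lambda_i-\sigma_1)H'\le0$ everywhere and $|H'|\ge1$ on $[-1,1]$. By (\ref{src}),
$$\int_{-2R}^{-R}\int_{|x-\sigma_1t|\le X}|v_i|\,dx\,dt\le\O(1)\Bigl(X+\frac RX\Bigr)=o(R).$$
In addition, $\int_{-2R}^{-R}\int_s^{s+hR}\|\phi_i(t)\|_{\L^1}dt\,ds=\O(1)hR=o(R)$. Hence there are times $s=s_\nu\in[-2R,-R]$ such that, for all linearly degenerate families,
$$\int_{|x-\sigma_1s|\le X}|v_i(s,x)|\,dx+\int_s^{s+hR}\|\phi_i(t)\|_{\L^1}dt\to0.$$

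\step2 Test (\ref{kato}) again, now with $\chi\bigl((|x-\sigma_1t|+K(t-s))/X\bigr)$. Here $\chi$ is smooth and nonincreasing, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty[\,$. The transport term is nonpositive, and the diffusion term contributes $\O(1)hR/X^2\to0$. Therefore
\begin{equation}\label{clean}
\sup_{s\le t\le s+hR}\ \int_{|x-\sigma_1t|\le hR}|v_i(t,x)|\,dx\to0.
\end{equation}
Move the origin to the point $(s+hR,\ \sigma_1(s+hR))$, and replace the scale $R$ by $h^2R$. A single shock is invariant under translations along its ray. Hence, by (\ref{slow}), the new sequence still satisfies {\bf (H)}. By (\ref{clean}) it also satisfies (\ref{nocon}). Lemmas~\ref{l:43} and \ref{l:44} thus apply, and the argument of Section~\ref{s:71} provides the points $(\tau_\ve,\xi_\ve)$. \eop

\end{document}
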